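\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Global weak solutions for the two-dimensional Navier--Stokes equations of an ideal gas without heat conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the full Navier--Stokes system for a polytropic ideal gas with constant viscosities and no heat conduction, the viscous heating being retained. On the two-dimensional torus, we construct a global weak solution for every initial state with finite energy and entropy bounded from below. The data may be large and may contain vacuum, and no cold or radiative pressure is added. The coefficients must satisfy $1<\gamma<2$ and $(\gamma-1)\mu\le\frac{8}{25}(2\mu+\lambda)$, which covers air with Stokes' relation. The proof adapts two ideas introduced by Bresch and Burtea for anisotropic barotropic flows: the comparison of the energy equation of a weak limit with the limit of the energy equations, and the absorption of a term of order zero by the damping of the pressure in finite Lebesgue norms.
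\end{abstract}

\section{Introduction and main result}

Our subject is the large-data Cauchy problem for a viscous ideal gas which does not conduct heat. In terms of the density $\rho$, the velocity $u$ and the pressure $p=R\rho\theta=(\gamma-1)\rho e$, the equations read
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=\dv S,\\
\partial_t p+\dv(pu)+(\gamma-1)\,p\dv u=(\gamma-1)\,Q(\nabla u),
\end{array}\right.
\end{equation}
where
\[
S=\mu(\nabla u+\nabla u^{T})+\lambda\dv u\,\mathrm{Id},\qquad Q(\nabla u)=S:\nabla u .
\]
The last equation is the balance of internal energy, and $Q$ is the viscous heating. We work on $\T=\mathbb R^2/\mathbb Z^2$ and prescribe
\begin{equation}\label{data}
(\rho,\rho u,p)|_{t=0}=(\rho_0,m_0,p_0).
\end{equation}

\medskip
\noindent1) \textit{Known results for barotropic and for heat-conducting fluids.}
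For the barotropic law $p=a\rho^\gamma$, global weak solutions with large data were obtained by P.-L. Lions \cite{Lions} and, for $\gamma>d/2$, by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. The planar endpoint $\gamma=1$ is treated by Plotnikov and Weigant \cite{PW} and by Yu \cite{Yu}. Hong, Peng and Zhu \cite{HPZ} recently reached $\gamma>4/3$ on three-dimensional tori.

When the energy equation is included, the multi-dimensional theories modify the law of the ideal gas. A cold pressure is added by Feireisl \cite{Fei}, and a radiative one as well by Feireisl and Novotn\'y \cite{FN}. Bresch and Desjardins \cite{BD} combine a singular cold pressure with density-dependent viscosities. In the plane, Pokorn\'y and Sk\v r\'i\v sovsk\'y \cite{PS} still need a logarithmic cold pressure and a radiative term. In all these works the temperature is compact because heat is conducted.

\medskip
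\noindent2) \textit{The case without heat conduction.}
In dimension one, system \eqref{NS} is well understood, both near equilibrium \cite{LZ} and for large data \cite{Li,LX}. In dimension three, Duan and Ma \cite{DM} construct global solutions close to a constant state. Smooth solutions with vacuum may blow up \cite{Xin}.

For large data in several dimensions, the closest results concern the model in which $Q$ is deleted from \eqref{NS}, so that the entropy is merely transported; see \cite{Lions} and Maltese et al.\ \cite{Mal}. That model loses the dissipated energy, and this loss is what bounds $\nabla u$ in $L^2$. To our knowledge, no global existence theorem for general large data is known for \eqref{NS} itself in any dimension $d\ge2$.

\medskip
\noindent3) \textit{The difficulties and the method.}
The total energy of \eqref{NS} is conserved, so it gives no bound on $\nabla u$. An entropy estimate controls $\nabla u$ only in a space $L^2_tL^\sigma_x$ with $\sigma<2$, and the pressure is a priori only in $L^\infty_tL^1_x$. Thus neither $Q$ nor $p\dv u$ is known to be integrable. Moreover, nothing regularizes $p$, and we cannot expect it to be strongly compact.

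We start from two ideas of Bresch and Burtea \cite{BB20,BB23}. The first is to subtract the energy equation of the weak limit from the weak limit of the energy equations, and to use the sign of what remains. For \eqref{NS}, with bars denoting weak limits, the remainder is formally
\begin{equation}\label{defect}
\Big(\overline{Q(\nabla u)}-Q(\nabla u)\Big)-\Big(\overline{p\dv u}-p\dv u\Big).
\end{equation}
If it is nonnegative, the weak limit is heated at least as much as \eqref{NS} requires, and strong convergence is not needed.

The terms of \eqref{defect} may be infinite, so the pressure has to be truncated. The truncation produces a term of the wrong sign, which involves the operator of order zero relating the shear to the divergence. Here we use the second idea of \cite{BB23}. Such a term cannot be controlled in $L^\infty$, but in finite Lebesgue norms it can be absorbed by the damping that the effective viscous flux exerts on the pressure. We carry out this absorption on the Young measure of the approximating sequence.

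\medskip
\noindent\textit{Assumptions and notations.}
We set $\nu=2\mu+\lambda$ and assume
\begin{equation}\tag{H1}\label{H1}
\mu>0,\qquad \mu+\lambda\ge0,\qquad 1<\gamma<2,
\end{equation}
\begin{equation}\tag{H2}\label{H2}
\kappa:=\frac{(\gamma-1)\mu}{\nu}\le\frac{8}{25}.
\end{equation}
The data satisfy $\rho_0\ge0$, $m_0=0$ where $\rho_0=0$, and, for some $K_0>0$,
\begin{equation}\tag{H3}\label{H3}
\int_{\T}\rho_0>0,\qquad E_0:=\int_{\T}\Big(\frac{|m_0|^2}{2\rho_0}+\frac{p_0}{\gamma-1}\Big)<\infty,\qquad \rho_0^\gamma\le K_0\,p_0 .
\end{equation}
The last condition says that the initial specific entropy is bounded from below. We write
\[
m=\rho u,\qquad E(t)=\int_{\T}\Big(\frac{\rho|u|^2}{2}+\frac{p}{\gamma-1}\Big),\qquad
\mathcal S(\rho,p)=\rho\log\frac{p}{\rho^\gamma},\qquad
\sigma=\frac{2\gamma}{2\gamma-1}\in\Big(\frac43,2\Big).
\]
The Sobolev exponent of $\sigma$ is $\sigma^*=2\gamma/(\gamma-1)$. We identify $\mathbb R^2$ with $\mathbb C$ and introduce the shear
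\[
A(u)=(\partial_1+i\partial_2)(u^1+iu^2),\qquad\text{so that}\qquad
Q(\nabla u)=\mu|A(u)|^2+(\mu+\lambda)(\dv u)^2 .
\]
The space $L^a(0,T;L^b(\T))$ is written $L^aL^b$, and $\iint$ is the integral over $(0,T)\times\T$.

\begin{definition}\label{defweak}
A global weak solution of \eqref{NS}--\eqref{data} is a triple $(\rho,u,p)$ with $\rho,p\ge0$ such that, for every $T>0$,
\[
\rho\in L^\infty L^\gamma,\qquad p,\ \rho|u|^2\in L^\infty L^1,\qquad u\in L^2W^{1,\sigma},\qquad \frac{Q(\nabla u)}{1+p}\in L^1L^1,
\]
and such that the following conditions hold.
\begin{itemize}
\item[(i)] The mass and momentum equations hold in the sense of distributions, with initial values $\rho_0$ and $m_0$.
\item[(ii)] For every $B\in C^1([0,\infty))$ with $0\le B'(s)\le C/(1+s)$,
\begin{equation}\label{inen}
\partial_tB(p)+\dv(B(p)u)+\big(\gamma pB'(p)-B(p)\big)\dv u\ge(\gamma-1)B'(p)\,Q(\nabla u).
\end{equation}
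This is understood against nonnegative test functions in $C_c^\infty([0,\infty)\times\T)$, with initial value $B(p_0)$.
\item[(iii)] $E(t)=E_0$ for almost every $t>0$.
\end{itemize}
\end{definition}

\noindent\textit{Main result.}

\begin{theorem}\label{main}
Assume \eqref{H1}--\eqref{H3}. Then \eqref{NS}--\eqref{data} has a global weak solution. Moreover, $\rho^\gamma\le K_0p$ almost everywhere, and
\begin{equation}\label{entropy}
\int_{\T}\mathcal S(\rho,p)(t)\ge\int_{\T}\mathcal S(\rho_0,p_0)\qquad\text{for almost every }t>0 .
\end{equation}
\end{theorem}

\begin{remark}
Hypothesis \eqref{H2} does not involve the data. It holds
\begin{itemize}
\item for all viscosities allowed by \eqref{H1} if $\gamma\le33/25$;
\item under Stokes' relation $\lambda=-2\mu/3$ if $\gamma\le107/75$, in particular for $\gamma=7/5$;
\item for $\gamma=5/3$ if $\lambda\ge\mu/12$, and for all $\gamma<2$ if $\lambda\ge9\mu/8$.
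\end{itemize}
The constant $8/25$ comes from a known bound on the Beurling transform. We do not know whether \eqref{H2} can be removed, and the proof does not extend to dimension three.
\end{remark}

\begin{remark}
As in \cite{Fei,FN}, the thermal equation is replaced by an inequality together with the balance of total energy. A weak solution which is smooth solves \eqref{NS} classically. Indeed, by \eqref{inen} the last equation of \eqref{NS} holds up to a nonnegative source, and by (iii) this source has zero integral. We do not claim uniqueness, the renormalized continuity equation, or the local forms of (iii) and \eqref{entropy}.
\end{remark}

\noindent\textit{Main steps and organization of the paper.}
For $0<\eps\le1$ we use the regularized system
\begin{equation}\label{reg}
\left\{\begin{array}{l}
\partial_t\rho+\dv m=\eps\Delta\rho,\\
\partial_t m+\dv(m\otimes u)+\nabla p=\dv S+\eps\Delta m,\\
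\partial_tp+\dv(pu)+(\gamma-1)p\dv u=(\gamma-1)f+\eps\Delta p,
\end{array}\right.
\end{equation}
with data $e^{\eps\Delta}(\rho_0,m_0,p_0)$. Such diffusions are compatible with the generalized entropies of \cite{Har}; see \cite{GP}. The heating is
\begin{equation}\label{heat}
f=Q_\eps(\nabla u)+\xi(t),\qquad Q_\eps=Q-\big(\sqrt Q-\eps^{-1}\big)_+^2,
\end{equation}
where
\begin{equation}\label{xi}
\eps\xi'+\xi=\int_{\T}\Big((Q-Q_\eps)(\nabla u)+\eps\rho|\nabla u|^2\Big),\qquad\xi(0)=0 .
\end{equation}
The function $Q_\eps$ is convex, grows linearly, and increases to $Q$ as $\eps\downarrow0$. The term $\xi\ge0$ returns the energy which the regularization removes.

Section \ref{s:basic} contains the basic estimates. With these alone, the kinetic energy and the pressure could concentrate, and Section \ref{s:int} shows that they do not. Approximate solutions are built in Section \ref{s:con}. In Section \ref{s:stab} we let $\eps\to0$ and give a meaning and a sign to \eqref{defect}. The appendix collects the results that we quote and two computations.

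\section{Proof of the main result}

We fix $T>0$. Constants $C$ may depend on $T$, on the coefficients and on the data, but not on $\eps$.

\subsection{Basic energy and entropy estimates}\label{s:basic}

In this subsection $(\rho,u,p)$ is a classical solution of \eqref{reg}--\eqref{xi} with $\rho,p>0$. The momentum equation is only tested against $u$, so the results also apply to Galerkin approximations.

The regularized data are smooth, with positive density and pressure. By Jensen's inequality they satisfy \eqref{H3} with the same $K_0$, their energy is at most $E_0$, and their total entropy is at least that of $(\rho_0,p_0)$. By Fatou's lemma their energy tends to $E_0$.

\medskip
\noindent\textbf{The energy.} The mass is conserved, and
\[
\frac{d}{dt}\int\frac{\rho|u|^2}{2}=\int\big(p\dv u-Q-\eps\rho|\nabla u|^2\big).
\]
Adding the pressure equation and using \eqref{xi}, we get
\begin{equation}\label{en}
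E(t)+\eps\xi(t)=E(0).
\end{equation}

\noindent\textbf{The entropies.} The function $Z=p^{1/\gamma}$ solves
\begin{equation}\label{Z}
\partial_tZ+\dv(Zu)-\eps\Delta Z=\frac{\gamma-1}{\gamma}Z^{1-\gamma}f+\eps(\gamma-1)\frac{|\nabla Z|^2}{Z}\ge0 .
\end{equation}
The maximum principle gives $K_0^{1/\gamma}Z\ge\rho$. With \eqref{en}, this yields
\begin{equation}\label{b1}
\rho^\gamma\le K_0p,\qquad
\|p\|_{L^\infty L^1}+\|\rho|u|^2\|_{L^\infty L^1}+\|\rho\|_{L^\infty L^\gamma}+\|m\|_{L^\infty L^{2\gamma/(\gamma+1)}}\le C .
\end{equation}
We integrate \eqref{Z} and use $\|Z\|_{L^s}\le C_s\|\sqrt Z\|_{H^1}^2$. For all $s<\infty$ we obtain
\begin{equation}\label{b2}
\iint\Big((1+p)^{\frac1\gamma-1}f+\eps\big|\nabla p^{\frac1{2\gamma}}\big|^2\Big)\le C,\qquad
\eps\|\rho\|_{L^1L^s}\le C_s .
\end{equation}
Since $f\ge\xi$, and $\int(1+p)^{1/\gamma-1}\ge1/C$ by Jensen's inequality, we have $\int_0^T\xi\le C$. Hence \eqref{en} and \eqref{xi} give
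\begin{equation}\label{b3}
\int_0^T|E(t)-E(0)|\,dt\le C\eps
\end{equation}
and
\begin{equation}\label{loss}
\iint\Big((Q-Q_\eps)(\nabla u)+\eps\rho|\nabla u|^2\Big)\le C .
\end{equation}
The function $\mathcal S$ is concave, so $\partial_t\mathcal S+\dv(\mathcal Su)-\eps\Delta\mathcal S\ge(\gamma-1)\rho f/p\ge0$. Therefore \eqref{entropy} holds.

\medskip
\noindent\textbf{The velocity.} By \eqref{b2} and \eqref{loss}, $\iint(1+p)^{1/\gamma-1}Q\le C$. As $\frac1\sigma=\frac12+\frac{\gamma-1}{2\gamma}$, H\"older's inequality and \eqref{b1} bound $A(u)$ in $L^2L^\sigma$. Lemma \ref{beur} then bounds $\nabla u$ in the same space. The mean of $u$ is controlled by
\[
\Big(\int\rho\Big)\Big|\int u\Big|\le\|m\|_{L^1}+\|\rho\|_{L^\gamma}\Big\|u-\int u\Big\|_{L^{\gamma'}},\qquad \gamma'<\sigma^* .
\]
We conclude that
\begin{equation}\label{b4}
\|u\|_{L^2W^{1,\sigma}}\le C .
\end{equation}
Finally, $\iint\rho|\nabla u|\le C\eps^{-1/2}$ by \eqref{loss}. The equation of $\rho\log\rho$ then gives $\eps\iint|\nabla\sqrt\rho|^2\le C\eps^{-1/2}$. Since $\dv m=\rho\dv u+2\sqrt\rho\,u\cdot\nabla\sqrt\rho$, we find
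\begin{equation}\label{b5}
\eps\iint|\dv m|\le C\eps^{1/4}.
\end{equation}

\begin{definition}\label{adm}
An approximate solution is a solution $(\rho,u,p,f)$ of \eqref{reg}, with the regularized data and $f\ge Q_\eps(\nabla u)$, which has the following properties for every $T$.
\begin{itemize}
\item It satisfies \eqref{entropy}, \eqref{b1}--\eqref{b3}, \eqref{b4} and \eqref{b5}.
\item One has $f\in L^2L^2$ and $u\in L^2H^1\cap L^{7/2}L^{7/2}$.
\item Each $v\in\{\rho,p\}$ lies in $L^2H^1\cap L^\infty L^s$ for all $s<\infty$, and $\partial_tv,\nabla^2v\in L^{5/4}L^{5/4}$.
\end{itemize}
The norms in the last two items may depend on $\eps$.
\end{definition}

\subsection{Integrability of the kinetic energy and of the pressure}\label{s:int}

We consider approximate solutions along a sequence $\eps\to0$ and omit the index $\eps$.

\subsubsection{Bounds for the momentum}

The bounds $m\in L^\infty L^{2\gamma/(\gamma+1)}$ and $u\in L^2L^{\sigma^*}$ involve exactly conjugate space exponents. We gain some room by means of an interaction Morawetz functional. Such functionals come from dispersive equations \cite{CKSTT}. Related uses of the positivity of $\rho u\otimes u+p\,\mathrm{Id}$ are found in \cite{PW,Serre}.

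\begin{lemma}\label{mom}
There are $r>2$ and $s>1$, with $\frac1s+\frac1{\sigma^*}<1$, such that $m$ is bounded in $L^rL^s$.
\end{lemma}

\pf
We show in Section \ref{s:mor} that
\begin{equation}\label{mor}
\int_0^TY(t)\,dt\le C,\qquad Y(t)=1+\int_{\T}\int_{\T}\frac{p(t,x)\rho(t,y)}{|x-y|}\,dx\,dy .
\end{equation}
Let $\mathcal D$ be a disc of radius $R\le1/2$. By \eqref{b1} and H\"older's inequality,
\[
Y\ge\frac1{2R}\int_{\mathcal D}\rho\int_{\mathcal D}p\ge\frac{R^{1-2\gamma}}{C}\Big(\int_{\mathcal D}\rho\Big)^{1+\gamma}.
\]
Thus $\int_{\mathcal D}\rho\le CY^{1/(1+\gamma)}R^\alpha$ with $\alpha=\frac{2\gamma-1}{\gamma+1}$. Lemma \ref{adams} gives
\[
\int\rho|u|^{r_0}\le CY^{\frac1{1+\gamma}}\|u\|_{W^{1,\sigma}}^{r_0},\qquad
r_0=\frac{\alpha\sigma}{2-\sigma}=\frac{\gamma(2\gamma-1)}{\gamma^2-1}.
\]
We have $r_0>2$ precisely because $\gamma<2$.

Choose $\tau\in(0,1)$ with $\frac{\tau}{1+\gamma}+\frac{\tau r_0}{2}\le1$, and put $r=2+\tau(r_0-2)$. Interpolation with the kinetic energy gives $\int\rho|u|^r\le C(\int\rho|u|^{r_0})^\tau$. Hence $\iint\rho|u|^r\le C$, by \eqref{mor} and \eqref{b4}. Writing $|m|=(\rho|u|^r)^{1/r}\rho^{1-1/r}$, we bound $m$ in $L^rL^s$ with
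\[
\frac1s=\frac1\gamma+\frac1r\Big(1-\frac1\gamma\Big)<\frac{\gamma+1}{2\gamma}=1-\frac1{\sigma^*}.
\]
This is the claim.
\epf

\subsubsection{Bounds for the pressure}

We write $\dot v=\partial_tv+u\cdot\nabla v$ and $\mathcal R_{ij}=\Delta^{-1}\partial_i\partial_j$. Following \cite{Lions}, we set $\Phi=\Delta^{-1}\dv m$ and apply $\Delta^{-1}\dv$ to the momentum equation:
\begin{equation}\label{Phi}
\dot\Phi=\nu\dv u-p+G+\eps\dv m,\qquad G=\int_{\T}p+[u^j,\mathcal R_{ij}]m^i .
\end{equation}
The function $\Phi$ is bounded in $L^\infty L^2$, and $\nabla\Phi$ is bounded in $L^rL^s$. By Lemma \ref{mom} and \eqref{b4}, the functions $m\otimes u$, $u\cdot\nabla\Phi$ and $G$ are bounded in $L^{a}L^{a}$ for some $a>1$.

Let $J_\ell$ be a standard mollifier in $x$ with an even kernel. For $a$ close enough to $1$ we also have
\begin{equation}\label{Gc}
\lim_{\ell\to0}\ \sup_\eps\|G-J_\ell G\|_{L^aL^a}=0 .
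\end{equation}
To see this, split $u=J_{\ell'}u+(u-J_{\ell'}u)$ in the commutator. The second piece is uniformly small in $L^2L^b$ for every $b<\sigma^*$ when $\ell'$ is small. For fixed $\ell'$, the commutator with the first piece is of order $-1$, so its contribution is bounded in $L^aW^{1,s}$.

Let $\mathcal C$ be the set of smooth functions on $[0,\infty)$ which are constant near infinity. For $g\in\mathcal C$,
\begin{equation}\label{geq}
\partial_tg(p)+\dv(g(p)u)-\eps\Delta g(p)=\Sigma_g:=(g-\gamma pg')\dv u+(\gamma-1)g'f-\eps g''|\nabla p|^2 .
\end{equation}
By \eqref{b2} and \eqref{b4}, both $\iint|\Sigma_g|$ and $\eps\iint|\nabla g(p)|^2$ are bounded.

Fix a smooth odd function $\Psi$ with $0\le\Psi'\le1$, $\Psi'=1$ on $[-1,1]$, and $\Psi'=0$ outside $[-2,2]$. Put $\Psi_L(y)=L\Psi(y/L)$, so that $|\Psi_L|\le2L$. For fixed smooth functions $\varphi$ and $\Phi^\sharp$, let $\Xi=\varphi\,\Psi_L(\Phi-\Phi^\sharp)$. The primitive $\Upsilon$ of $(\Psi_L')^2$ which vanishes at $0$ is bounded. Hence, by \eqref{b5},
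\[
\eps\iint|\nabla\Psi_L(\Phi-\Phi^\sharp)|^2=-\eps\iint\Upsilon(\Phi-\Phi^\sharp)\,(\dv m-\Delta\Phi^\sharp)\longrightarrow0 .
\]
It follows that $\eps\iint\nabla g(p)\cdot\nabla\Xi\to0$. Multiplying \eqref{geq} by $\Xi$, we obtain
\begin{equation}\label{dual}
\iint g(p)\,\dot\Xi=\Big[\int g(p)\,\Xi\Big]_0^T-\iint\Xi\,\Sigma_g+o(1)\qquad\text{as }\eps\to0 .
\end{equation}
These computations are justified because $g(p)$ and $\Xi$ are bounded, belong to $L^2H^1$, and have time derivatives in $L^{5/4}L^{5/4}$.

\begin{lemma}\label{equi}
The sequence of pressures is equi-integrable on $(0,T)\times\T$.
\end{lemma}

\pf
By \eqref{Phi}, $p=H-\dot\Phi$, where $H=\nu\dv u+G+\eps\dv m$ is equi-integrable. We multiply this identity by $1-\Psi_L'(\Phi)$ and integrate:
\[
\iint\big(1-\Psi_L'(\Phi)\big)p\le\iint_{\{|\Phi|>L\}}|H-u\cdot\nabla\Phi|+2\sup_t\int_{\{|\Phi|>L\}}|\Phi| .
\]
The right-hand side tends to $0$ as $L\to\infty$, uniformly in $\eps$.

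Next, take $g\in\mathcal C$ with $0\le g\le1$, $g=0$ on $[0,1/2]$ and $g=1$ on $[1,\infty)$. For $K\ge1$ put $g_K=g(\cdot/K)$. From \eqref{b1} and \eqref{b2},
\[
\sup_t\int g_K(p)\le\frac CK,\qquad\iint|\Sigma_{g_K}|\le C\iint_{\{p>K/2\}}|\dv u|+CK^{-1/\gamma}.
\]
We use \eqref{dual} with $\varphi=1$ and $\Phi^\sharp=0$:
\[
\iint g_K(p)\Psi_L'(\Phi)\,p\le\iint_{\{p>K/2\}}\big(|H|+CL|\dv u|\big)+CLK^{-1/\gamma}+o(1).
\]
The set $\{p>K/2\}$ has measure at most $C/K$. We add the two estimates and let $\eps\to0$, then $K\to\infty$, then $L\to\infty$. This gives $\lim_{K\to\infty}\limsup_{\eps\to0}\iint_{\{p>K\}}p=0$.
\epf

\subsection{Construction of a sequence of approximate solutions}\label{s:con}

\begin{proposition}\label{exist}
For every $\eps\in(0,1]$ there is an approximate solution.
\end{proposition}

\pf
Let $X_N$ be the space of vector-valued trigonometric polynomials of degree at most $N$. We project the momentum equation on $X_N$ and take as $u(0)$ the projection of the regularized initial velocity.

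Given $u\in C([0,\tau];X_N)$, we solve in turn the linear equations for $\rho$, $\xi$ and $p$. The maximum principle gives $\rho,p>0$, and these three functions depend on $u$ in a locally Lipschitz way. The usual contraction argument \cite[Chapter 7]{Fei} provides a local solution. The estimates of Section \ref{s:basic} bound $u$ in $L^2(0,T;X_N)$. Hence $\rho$ stays away from zero, $u$ stays bounded by \eqref{en}, and the solution is global.

We now derive bounds which may depend on $\eps$ but not on $N$. Since $Q\le2(Q-Q_\eps)+2\eps^{-2}$, estimate \eqref{loss} bounds $u$ in $L^2H^1$. By \eqref{heat} and \eqref{en}, $f\le C_\eps(1+|\nabla u|)$. Thus each $v\in\{\rho,1/\rho,p\}$ satisfies
\[
\dot v-\eps\Delta v\le C_\eps(1+v)(1+|\nabla u|).
\]
For $2\le s<\infty$ put $y=(1+v)^{s/2}$. Ladyzhenskaya's inequality gives
\[
\frac d{dt}\|y\|_{L^2}^2+\eps\|\nabla y\|_{L^2}^2\le C_{\eps,s}(1+\|\nabla u\|_{L^2})\|y\|_{L^2}\|y\|_{H^1}.
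\]
By Gronwall's lemma, $v$ is bounded in $L^\infty L^s\cap L^2H^1$.

The bounds on $1/\rho$ and on the kinetic energy show that $u$ is bounded in $L^\infty L^b$ for all $b<2$. By interpolation with $L^2H^1$, it is bounded in $L^{7/2}L^{7/2}$. Therefore $\partial_tv-\eps\Delta v$ is bounded in $L^{5/4}L^{5/4}$ for $v\in\{\rho,p\}$. Maximal regularity bounds $\partial_tv$ and $\nabla^2v$ in this space.

Let $N\to\infty$ along a subsequence. By the Aubin--Lions lemma, $\rho$ and $p$ converge strongly. The projected momentum equation makes $m$ compact in $L^2H^{-1}$, so $m\otimes u$ converges weakly to the right limit. The heating converges weakly in $L^2L^2$, and its limit is at least $Q_\eps(\nabla u)$ by convexity. The bounds in Definition \ref{adm} are preserved by semicontinuity. A diagonal argument in $T$ concludes the proof.
\epf

\subsection{Stability of solutions for \eqref{reg}}\label{s:stab}

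We now restore the index $\eps$. All extractions are made diagonally in $T$. By Sections \ref{s:basic} and \ref{s:int}, we may assume that
\[
\left\{\begin{array}{l}
\rho_\eps\to\rho\ \text{ in }C([0,T];L^\gamma_{\rm weak}),\qquad m_\eps\to m\ \text{ in }C([0,T];L^{2\gamma/(\gamma+1)}_{\rm weak}),\\
u_\eps\rightharpoonup u\ \text{ in }L^2W^{1,\sigma},\qquad p_\eps\rightharpoonup p\ \text{ in }L^1L^1 .
\end{array}\right.
\]
Lemmas \ref{mom} and \ref{prod} show that $m=\rho u$ and $m_\eps\otimes u_\eps\rightharpoonup\rho u\otimes u$. This gives (i) in Definition \ref{defweak}. Taking the trace and using \eqref{b3}, we get (iii). The inequality $\rho^\gamma\le K_0p$ and \eqref{entropy} pass to the limit by convexity. It remains to prove (ii).

After a further extraction, $(p_\eps,\dv u_\eps,A(u_\eps))$ generates a Young measure. At almost every $(t,x)$ we regard it as the law of random variables $(P,D,A)$, and we denote the expectation by $\av{\cdot}$. Equi-integrable continuous functions of the sequence converge weakly to their expectation. In particular,
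\[
\av P=p,\qquad\av D=\dv u,\qquad\av A=A(u).
\]
Since $\frac14+\frac1\sigma<1$, the sequence $(1+p_\eps)^{1/4}|\nabla u_\eps|$ is equi-integrable. We put
\[
F=\nu\dv u-p .
\]

\subsubsection{The effective viscous flux and the shear}

The next lemma is Lions' identity \cite{Lions}. Here the source in \eqref{geq} is only bounded in $L^1$. We handle it by a truncation in the manner of Boccardo and Murat \cite{BM}; see also \cite{CDM}.

\begin{lemma}\label{flux}
At almost every point, $\av{P^{5/4}}<\infty$, and
\begin{equation}\label{evf}
\nu\av{g(P)D}=\av{g(P)(P+F)}
\end{equation}
for every continuous $g$ with $|g(s)|\le C(1+s^{1/4})$.
\end{lemma}

\pf
Let first $g\in\mathcal C$, and put $\bar g=\av{g(P)}$. By \eqref{geq}, \eqref{Gc} and Lemma \ref{prod},
\[
g(p_\eps)u_\eps\rightharpoonup\bar g\,u,\qquad g(p_\eps)G_\eps\rightharpoonup\bar g\,\overline G,
\]
where $\overline G$ is the weak limit of $G_\eps$. By Lemma \ref{equi} and \eqref{Phi}, the sequences $\partial_t\Phi_\eps$ and $X_\eps=\partial_t\Phi_\eps+u_\eps\cdot\nabla\Phi_\eps$ are equi-integrable. Thus $\Phi_\eps\to\Phi$ in $L^1L^1$, with $\partial_t\Phi\in L^1L^1$ and $\nabla\Phi\in L^rL^s$. Let $X_g$ be a weak limit point of $g(p_\eps)X_\eps$.

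We use \eqref{dual} with $\varphi\in C_c^\infty((0,T)\times\T)$ and let $\eps\to0$. All the terms in which $\Psi_L$ is not differentiated are $O(L)$, so
\[
\Big|\iint\varphi\,\Psi_L'(\Phi-\Phi^\sharp)\Big(X_g-\bar g\,(\partial_t\Phi^\sharp+u\cdot\nabla\Phi^\sharp)\Big)\Big|\le C_{g,\varphi}L .
\]
The constant does not depend on $\Phi^\sharp$. We let $\Phi^\sharp$ run through space-time mollifications of $\Phi$, and then let $L\to0$. This gives $X_g=\bar g\,(\partial_t\Phi+u\cdot\nabla\Phi)$.

Multiplying \eqref{Phi} by $g(p_\eps)$ and using \eqref{b5}, we obtain
\[
\av{g(P)(\nu D-P)}=\bar g\,(\partial_t\Phi+u\cdot\nabla\Phi-\overline G).
\]
The choice $g=1$ identifies the last bracket with $F$, which proves \eqref{evf} for $g\in\mathcal C$.

Using a countable dense family, we get \eqref{evf}, outside a single null set, for all continuous $g$ with a finite limit at infinity. Take $g(s)=\min(s^{1/4},K)$ and let $K\to\infty$. Since $\av{P^{1/4}|D|}<\infty$, we find $\av{P^{5/4}}<\infty$. The general case follows by dominated convergence.
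\epf

The identity \eqref{evf} describes the oscillations of the divergence. The next lemma transfers this information to the shear. The norms $N_s$ are defined in Lemma \ref{beur}, and the dot is the scalar product of $\mathbb R^2$.

\begin{lemma}\label{shear}
Let $g\ge0$ be continuous with a finite limit at infinity, and write $g$ for $g(P)$. After extraction, one can add to $(P,D,A)$ a random variable $M\in\mathbb C$ such that, almost everywhere,
\[
\av M=0,\qquad\nu\av{A\cdot M}=\av{Pg}-p\av g,\qquad\av{|M|^2}\le\av{g^2}-\av g^2,
\]
and $\av{|M|^s}\le N_s^s\av{g^s}$ for $2\le s\le5$.
\end{lemma}

\pf
Put $v_\eps=g(p_\eps)-\av g$ and $M_\eps=\mathcal B^*v_\eps$. Both sequences are bounded, and tend weakly to $0$, in $L^sL^s$ for every $s\in(1,\infty)$. We take the Young measure generated jointly with $M_\eps$, so that $\av M=0$.

By \eqref{geq} and uniform approximation of $g$ by elements of $\mathcal C$, we have $v_\eps\to0$ strongly in $L^sW^{-1,s}$. For smooth $\varphi\ge0$ the commutator $[\varphi,\mathcal B^*]$ is of order $-1$. Hence
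\[
\varphi M_\eps-\mathcal B^*(\varphi v_\eps)\to0\qquad\text{in }L^sL^s\text{ for all }s<\infty .
\]
Since $\operatorname{Re}\mathcal BA(u_\eps)=\dv u_\eps$, we deduce that
\[
\iint\varphi\,A(u_\eps)\cdot M_\eps=\iint\varphi\,v_\eps\dv u_\eps+o(1).
\]
Thus $\av{A\cdot M}=\av{D(g-\av g)}$, and \eqref{evf} gives the second identity.

In the same way,
\[
\iint\varphi^s\av{|M|^s}\le N_s^s\iint\varphi^s\av{|g-\av g|^s}.
\]
As $\varphi$ is arbitrary, this inequality holds pointwise. For $s=2$ it is the third claim. For the last one we use
\[
|y-c|^s\le y^s-c^s-sc^{s-1}(y-c)\qquad(y,c\ge0,\ s\ge2),
\]
which yields $\av{|g-\av g|^s}\le\av{g^s}$.
\epf

\subsubsection{The sign of the energy defect}

We truncate the pressure by a concave function whose exponent of growth decreases very slowly from $1$ to $1/4$. In this way the loss is governed by the rate at which $N_s$ departs from $N_2=1$. The use of this rate is in the spirit of \cite{IS}.

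Let $\Lambda=3.1$, let $n$ be a large integer, and put $\delta=3/n$. For $k\ge1$ set
\[
w(y)=\big(1+(y/k)^\delta\big)^n,\qquad W(y)=w(e^\Lambda y).
\]
We define $h$, $\beta$ and $b$, as functions of $s\ge0$ depending on $k$, by
\begin{equation}\label{hb}
s=hW(h),\qquad\beta(s)=\frac1{w(h)},\qquad b(s)=\int_0^s\beta .
\end{equation}
The following lemma is proved in Section \ref{s:trunc}. It is the only place where \eqref{H2} is used.

\begin{lemma}\label{trunc}
The integer $n$ can be fixed so that, for all $k\ge1$ and $s\ge0$,
\begin{equation}\label{key}
b-s\beta\ge\kappa\,(s\beta-h).
\end{equation}
The function $b$ is concave, and
\[
h\le s\beta\le b\le s,\qquad\beta\le C_k(1+s)^{-3/4},\qquad b\le C_ks^{1/4},\qquad1\le w(h)\le2^n+s .
\]
For fixed $s$, one has $h\to s$, $b\to s$ and $\beta\to1$ as $k\to\infty$.
\end{lemma}

From now on $h$, $\beta$ and $b$ are evaluated at $P$ inside the brackets, and $w$, $W$ are evaluated at $h(P)$. Define
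\begin{equation}\label{Gk}
\mathcal G_k=\av{(b-\gamma P\beta)D}+(\gamma-1)\av{\beta\,\big(\mu|A|^2+(\mu+\lambda)D^2\big)} .
\end{equation}

\begin{proposition}\label{sign}
Almost everywhere,
\[
\mathcal G_k\ge-C\av b\,(|F|+p),\qquad
\liminf_{k\to\infty}\mathcal G_k\ge(\gamma-1)\big(Q(\nabla u)-p\dv u\big),
\]
where $k$ runs through the integers and $C$ does not depend on $k$.
\end{proposition}

\pf
\textit{The divergence.} By Lemmas \ref{flux} and \ref{trunc}, the expectations $\av{bP}$, $\av{\beta P^2}$ and $\av{h^5}$ are finite, and
\begin{equation}\label{d1}
\nu\av{(b-\gamma P\beta)D}=\av{(b-\gamma P\beta)(P+F)} .
\end{equation}
We multiply $\nu^2D^2\ge2\nu D(P+F)-(P+F)^2$ by $\beta$ and use \eqref{evf} again:
\begin{equation}\label{d2}
\nu^2\av{\beta D^2}\ge\av{\beta(P+F)^2}.
\end{equation}

\textit{The shear.} Let $M$ be given by Lemma \ref{shear} for $g=\min(h,K)$, with $K\in\mathbb N$. For $0<a\le3$, H\"older's inequality and Lemma \ref{beur} give
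\[
\av{|M|^2h^a}\le N_{2+a}^2\av{h^{2+a}}\le e^{3.08\,a}\av{h^{2+a}} .
\]
By the binomial formula, $w-1$ is a combination with positive coefficients of the powers $h^{j\delta}$, $1\le j\le n$. With $1+\eta=e^{0.02\,\delta}$, we therefore have
\begin{equation}\label{abs}
(1+\eta)\av{(w-1)|M|^2}\le\av{h^2(W-1)}=\av{Ph}-\av{h^2}.
\end{equation}
Put
\[
c_k=1+(1+\eta^{-1})\av{w-1},\qquad A_*=\frac{A(u)}{c_k},\qquad X=A_*+\frac M\nu .
\]
Since $\beta=1/w$, we have $\beta|A|^2\ge2A\cdot X-w|X|^2$. Also,
\[
w|X|^2\le|X|^2+(w-1)\Big((1+\eta^{-1})|A_*|^2+(1+\eta)\frac{|M|^2}{\nu^2}\Big).
\]
We take expectations and use Lemma \ref{shear} and \eqref{abs}:
\[
\av{\beta|A|^2}\ge\frac{|A(u)|^2}{c_k}+\frac1{\nu^2}\Big(2\av{Pg}-2p\av g-\av{g^2}+\av g^2-\av{Ph}+\av{h^2}\Big).
\]
Letting $K\to\infty$, we arrive at
\begin{equation}\label{d3}
\av{\beta|A|^2}\ge\frac{|A(u)|^2}{c_k}+\frac1{\nu^2}\Big(\av{Ph}-2p\av h+\av h^2\Big).
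\end{equation}

\textit{The absorption.} We insert \eqref{d1}, \eqref{d2} and \eqref{d3} into \eqref{Gk}. Using $\mu+\lambda=\nu-\mu$, we find
\begin{equation}\label{split}
\mathcal G_k\ge\frac1\nu\Big\langle P\,\big(b-P\beta-\kappa(P\beta-h)\big)\Big\rangle+\mathcal I_k,
\end{equation}
where
\[
\mathcal I_k=\frac F\nu\av{b-\gamma P\beta}
+(\gamma-1)\Big\{\frac{\mu+\lambda}{\nu^2}\big(2F\av{P\beta}+F^2\av\beta\big)
+\frac\mu{\nu^2}\big(\av h^2-2p\av h\big)+\frac{\mu|A(u)|^2}{c_k}\Big\}.
\]
The first term on the right of \eqref{split} contains all the moments of $P$ that may diverge as $k\to\infty$. It is nonnegative by \eqref{key}. Since $h\le P\beta\le b$, we have $\mathcal I_k\ge-C\av b(|F|+p)$, which is the first claim.

The expectations in $\mathcal I_k$ only involve functions dominated by $C(1+P)$. Therefore $c_k\to1$ and
\[
\frac{\mathcal I_k}{\gamma-1}\longrightarrow-\frac{Fp}\nu+\frac{\mu+\lambda}{\nu^2}(2Fp+F^2)-\frac{\mu p^2}{\nu^2}+\mu|A(u)|^2 .
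\]
Substituting $F=\nu\dv u-p$, we see that this limit equals $Q(\nabla u)-p\dv u$.
\epf

\subsubsection{The internal energy inequality and conclusion}

As $b$ is concave and $f_\eps\ge Q_\eps(\nabla u_\eps)$, the pressure equation gives
\[
\partial_tb(p_\eps)+\dv(b(p_\eps)u_\eps)-\eps\Delta b(p_\eps)\ge\big(b(p_\eps)-\gamma p_\eps\beta(p_\eps)\big)\dv u_\eps+(\gamma-1)\beta(p_\eps)Q_\eps(\nabla u_\eps).
\]
To justify this, one first uses the smooth function $b(\cdot+\tau)$ and lets $\tau\downarrow0$.

We let $\eps\to0$ with $k$ fixed, and treat the terms as follows.
\begin{itemize}
\item In $L^\infty L^3$, the sequence $b(p_\eps)$ is uniformly approximated by $g(p_\eps)$ with $g\in\mathcal C$. Hence $b(p_\eps)u_\eps\rightharpoonup\av bu$.
\item The first term on the right is equi-integrable.
\item The last term is nonnegative, and it is bounded in $L^1L^1$ by \eqref{b2}. Since $Q_\eps\uparrow Q$, Fatou's lemma for Young measures bounds its limit from below by the last term of \eqref{Gk}.
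\end{itemize}
Consequently $\mathcal G_k\in L^1L^1$, and $b_k:=\av b\in L^\infty L^4$ satisfies
\[
\partial_tb_k+\dv(b_ku)\ge\mathcal G_k,\qquad\text{with initial value }b(p_0).
\]

Let $B$ be as in Definition \ref{defweak}. By Lemma \ref{ren},
\begin{equation}\label{last}
\partial_tB(b_k)+\dv(B(b_k)u)+\big(b_kB'(b_k)-B(b_k)\big)\dv u\ge B'(b_k)\,\mathcal G_k,
\end{equation}
with initial value $B(b(p_0))$. We have $0\le b_k\le p$ and $b_k\to p$ almost everywhere. Since $B$ grows at most logarithmically, the left-hand side and the initial term converge by dominated convergence.

The function $sB'(s)$ is bounded. By Proposition \ref{sign}, the right-hand side of \eqref{last} is thus at least $-C(|F|+p)$, which is integrable. Fatou's lemma and Proposition \ref{sign} give
\[
\partial_tB(p)+\dv(B(p)u)+\big(pB'(p)-B(p)\big)\dv u\ge(\gamma-1)B'(p)\big(Q(\nabla u)-p\dv u\big),
\]
with initial value $B(p_0)$. This is \eqref{inen}. The choice $B(s)=\log(1+s)$ shows that $Q(\nabla u)/(1+p)$ is integrable. Theorem \ref{main} is proved.

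\section{Appendix}

\subsection{Appendix A: tool box}

Let $\mathcal B$ be the Beurling transform on $\T$, that is, the Fourier multiplier with symbol $(j_1-ij_2)/(j_1+ij_2)$ for $j\in\mathbb Z^2\setminus\{0\}$, and $0$ for $j=0$. Let $N_s$ be its norm on $L^s(\T;\mathbb C)$. The adjoint $\mathcal B^*$ is conjugate to $\mathcal B$ and has the same norm on $L^s$.

\begin{lemma}\label{beur}
One has $\mathcal BA(u)=\dv u+i\operatorname{curl}u$, and hence $\|\nabla u\|_{L^s}\le C_s\|A(u)\|_{L^s}$ for $1<s<\infty$. Moreover, $N_2=1$ and
\[
N_{2+a}^2\le e^{3.08\,a}\qquad\text{for }0\le a\le3 .
\]
\end{lemma}

\pf
The identity and the value of $N_2$ are read on the symbols. Ba\~nuelos and Janakiraman \cite{BJ} proved that, for $s\ge2$, the Beurling transform has norm at most $\sqrt{2s(s-1)}$ on $L^s(\mathbb C)$. The symbol has mean zero on discs centred at the origin, so de Leeuw's theorem \cite{dL} transfers this bound to $\T$. Thus $N_5^2\le40$. By the Riesz--Thorin theorem,
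\[
\log N_{2+a}^2\le\frac{5a}{3(2+a)}\log40\le\frac{5\log40}{6}\,a\le3.08\,a .
\]
\epf

The following trace inequality is due to D. R. Adams; see \cite[Section 7.2]{AH}.

\begin{lemma}\label{adams}
Let $1<\sigma<2$, $0<\alpha\le2$ and $r_0=\alpha\sigma/(2-\sigma)>\sigma$. Suppose that $\rho\ge0$ satisfies $\int_{\mathcal D}\rho\le KR^\alpha$ for every disc $\mathcal D\subset\T$ of radius $R\le1/2$. Then $\int\rho|v|^{r_0}\le CK\|v\|_{W^{1,\sigma}}^{r_0}$.
\end{lemma}

The next statement is a form of \cite[Lemma 5.1]{Lions}.

\begin{lemma}\label{prod}
Let $a,b,a_1,b_1>1$ satisfy $\frac1a+\frac1{a_1}<1$ and $\frac1b+\frac1{b_1}\le1$. Suppose that $v_\eps\rightharpoonup v$ weakly-$*$ in $L^aL^b$, with $\partial_tv_\eps$ bounded in $L^1W^{-2,1}$. Suppose also that $z_\eps\rightharpoonup z$ in $L^{a_1}L^{b_1}$, with $\sup_\eps\|z_\eps-J_\ell z_\eps\|_{L^{a_1}L^{b_1}}\to0$ as $\ell\to0$. Then $v_\eps z_\eps\to vz$ in the sense of distributions.
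\end{lemma}

\pf
Up to an error which is uniformly small as $\ell\to0$, the integral $\iint\varphi v_\eps z_\eps$ equals $\iint J_\ell(\varphi v_\eps)z_\eps$. For fixed $\ell$, the sequence $J_\ell(\varphi v_\eps)$ is compact in $L^{a_1'}L^\infty$.
\epf

\begin{lemma}\label{ren}
Let $0\le v\in L^\infty L^4$, $u\in L^2W^{1,\sigma}$ with $\sigma\ge4/3$, and $\mathcal G\in L^1L^1$. Suppose that $\partial_tv+\dv(vu)\ge\mathcal G$, with initial value $v_0\in L^4$, $v_0\ge0$. If $B\in C^1$ has a bounded nonnegative derivative, then
\[
\partial_tB(v)+\dv(B(v)u)+\big(vB'(v)-B(v)\big)\dv u\ge B'(v)\,\mathcal G,
\]
with initial value $B(v_0)$.
\end{lemma}

\pf
For $t<0$ set $v=v_0$, $u=0$ and $\mathcal G=0$. The inequality then holds across $t=0$. By the commutator lemma of DiPerna and Lions \cite{DL},
\[
\partial_tJ_\ell v+\dv(uJ_\ell v)\ge J_\ell\mathcal G+r_\ell,\qquad r_\ell\to0\ \text{ in }L^1L^1 .
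\]
For almost every $x$, the function $t\mapsto J_\ell v$ is the sum of an absolutely continuous function and a nondecreasing one. Since $B'\ge0$, the chain rule preserves the inequality. It remains to let $\ell\to0$.
\epf

\subsection{Appendix B: detailed computations}

\subsubsection{The interaction functional}\label{s:mor}

We prove \eqref{mor}. Let $V$ be an even function on $\T$, smooth away from $0$ and equal to $|x|$ near $0$. Then
\[
|\nabla V|\le C,\qquad\nabla^2V\ge-C\,\mathrm{Id},\qquad\Delta V\ge\frac1{|x|}-C,\qquad\nabla^2V\in L^\sigma .
\]
Convolution with $\nabla\Delta V$ is a singular integral operator, bounded on $L^s$ for $1<s<\infty$. The computation below is made with $J_\ell V$ in place of $V$. The bounds are uniform in $\ell$, and one concludes by Fatou's lemma.

The functional $\mathcal M(t)=\int m\cdot(\nabla V*\rho)$ is bounded by \eqref{b1}. From the first two equations of \eqref{reg},
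\begin{align*}
\mathcal M'={}&\frac12\int_{\T}\int_{\T}\rho(x)\rho(y)\,\nabla^2V(x-y):\big(u(x)-u(y)\big)^{\otimes2}\,dx\,dy
+\int p\,(\Delta V*\rho)\\
&-\int S:(\nabla^2V*\rho)+2\eps\int m\cdot(\nabla\Delta V*\rho).
\end{align*}
By \eqref{b1}, the first term is at least $-C$ and the second is at least $Y-C$. Since $\sigma'=2\gamma$ and $1+\frac1{2\gamma}=\frac1\sigma+\frac1\gamma$, Young's inequality gives
\[
\Big|\int S:(\nabla^2V*\rho)\Big|\le\|S\|_{L^\sigma}\|\nabla^2V\|_{L^\sigma}\|\rho\|_{L^\gamma}\le C\|\nabla u\|_{L^\sigma}.
\]
The last term is bounded by
\[
C\eps\|m\|_{L^{2\gamma/(\gamma+1)}}\|\rho\|_{L^{\sigma^*}}\le C\eps\|\rho\|_{L^{\sigma^*}} .
\]
We integrate in time and use \eqref{b2} and \eqref{b4} to obtain \eqref{mor}.

\subsubsection{The truncation of the pressure}\label{s:trunc}

We prove Lemma \ref{trunc}. Put
\[
\alpha(y)=\frac{yw'(y)}{w(y)}=\frac{3(y/k)^\delta}{1+(y/k)^\delta},\qquad
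\omega(y)=\log\frac{W(y)}{w(y)}=\int_0^\Lambda\alpha(e^\tau y)\,d\tau\in[0,3\Lambda].
\]
For $0<\tau\le1$ we have $\alpha(\tau y)\ge\tau^\delta\alpha(y)$. It follows that
\[
\omega(y)\le\Lambda e^{\Lambda\delta}\alpha(y),\qquad
\omega(\tau y)\ge\tau^\delta\omega(y)\ge\omega(y)+3\Lambda\delta\log\tau .
\]
By \eqref{hb} and an integration by parts,
\[
b-s\beta=\int_0^hyW(y)\frac{w'(y)}{w(y)^2}\,dy=h\int_0^1e^{\omega(\tau h)}\alpha(\tau h)\,d\tau
\ge\frac{h\,e^{\omega(h)}\alpha(h)}{1+\delta(1+3\Lambda)} .
\]
On the other hand,
\[
s\beta-h=h\big(e^{\omega(h)}-1\big)\le h\,e^{\omega(h)}\omega(h)\le\Lambda e^{\Lambda\delta}\,h\,e^{\omega(h)}\alpha(h).
\]
Thus \eqref{key} holds as soon as
\[
\kappa\Lambda\,e^{\Lambda\delta}\big(1+\delta(1+3\Lambda)\big)\le1 .
\]
By \eqref{H2}, $\kappa\Lambda\le0.992$, so this is true when $n$ is large enough.

The function $\beta$ decreases from $1$, and $W\ge w$. Hence $b$ is concave and $h\le s\beta\le b\le s$. Since $w(h)\ge(h/k)^3$, we have
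\[
s\le e^{3\Lambda}h\,w(h)\le e^{3\Lambda}k\,w(h)^{4/3},
\]
which gives the bounds on $\beta$ and $b$. If $h\le1$ then $w(h)\le2^n$, and if $h\ge1$ then $w(h)\le W(h)\le s$. Finally, $1\le w(h)\le W(h)\le W(s)\to1$ as $k\to\infty$, which gives the three limits.

\begin{thebibliography}{CKSTT04}

\bibitem[AH96]{AH} D. R. Adams and L. I. Hedberg. \emph{Function Spaces and Potential Theory}. Springer, 1996.

\bibitem[BB20]{BB20} D. Bresch and C. Burtea. Global existence of weak solutions for the anisotropic compressible Stokes system. \emph{Ann. Inst. H. Poincar\'e C}, 37, 2020.

\bibitem[BB23]{BB23} D. Bresch and C. Burtea. Extension of the Hoff solutions framework to cover Navier--Stokes equations for a compressible fluid with anisotropic viscous-stress tensor. \emph{Indiana Univ. Math. J.}, 72, 2023.

\bibitem[BD07]{BD} D. Bresch and B. Desjardins. On the existence of global weak solutions to the Navier--Stokes equations for viscous compressible and heat conducting fluids. \emph{J. Math. Pures Appl.}, 87, 2007.

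\bibitem[BJ08]{BJ} R. Ba\~nuelos and P. Janakiraman. $L^p$-bounds for the Beurling--Ahlfors transform. \emph{Trans. Amer. Math. Soc.}, 360, 2008.

\bibitem[BM92]{BM} L. Boccardo and F. Murat. Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations. \emph{Nonlinear Anal.}, 19, 1992.

\bibitem[CDM11]{CDM} S. Conti, G. Dolzmann and S. M\"uller. The div-curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$. \emph{C. R. Math.}, 349, 2011.

\bibitem[CKSTT04]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\mathbb R^3$. \emph{Comm. Pure Appl. Math.}, 57, 2004.

\bibitem[dL65]{dL} K. de Leeuw. On $L_p$ multipliers. \emph{Ann. of Math.}, 81, 1965.

\bibitem[DL89]{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98, 1989.

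\bibitem[DM08]{DM} R. Duan and H. Ma. Global existence and convergence rates for the 3-D compressible Navier--Stokes equations without heat conductivity. \emph{Indiana Univ. Math. J.}, 57, 2008.

\bibitem[Fei04]{Fei} E. Feireisl. \emph{Dynamics of Viscous Compressible Fluids}. Oxford University Press, 2004.

\bibitem[FN09]{FN} E. Feireisl and A. Novotn\'y. \emph{Singular Limits in Thermodynamics of Viscous Fluids}. Birkh\"auser, 2009.

\bibitem[FNP01]{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a. On the existence of globally defined weak solutions to the Navier--Stokes equations. \emph{J. Math. Fluid Mech.}, 3, 2001.

\bibitem[GP14]{GP} J.-L. Guermond and B. Popov. Viscous regularization of the Euler equations and entropy principles. \emph{SIAM J. Appl. Math.}, 74, 2014.

\bibitem[Har83]{Har} A. Harten. On the symmetric form of systems of conservation laws with entropy. \emph{J. Comput. Phys.}, 49, 1983.

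\bibitem[HPZ26]{HPZ} G. Hong, H. Peng and C. Zhu. Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$. arXiv:2611.25843, 2026.

\bibitem[IS94]{IS} T. Iwaniec and C. Sbordone. Weak minima of variational integrals. \emph{J. Reine Angew. Math.}, 454, 1994.

\bibitem[Li20]{Li} J. Li. Global well-posedness of non-heat conductive compressible Navier--Stokes equations in 1D. \emph{Nonlinearity}, 33, 2020.

\bibitem[Lio98]{Lions} P.-L. Lions. \emph{Mathematical Topics in Fluid Mechanics, Volume 2: Compressible Models}. Oxford University Press, 1998.

\bibitem[LX20]{LX} J. Li and Z. Xin. Entropy bounded solutions to the one-dimensional compressible Navier--Stokes equations with zero heat conduction and far field vacuum. \emph{Adv. Math.}, 361, 2020.

\bibitem[LZ99]{LZ} T.-P. Liu and Y. Zeng. Compressible Navier--Stokes equations with zero heat conductivity. \emph{J. Differential Equations}, 153, 1999.

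\bibitem[MMM+16]{Mal} D. Maltese, M. Mich\'alek, P. B. Mucha, A. Novotn\'y, M. Pokorn\'y and E. Zatorska. Existence of weak solutions for compressible Navier--Stokes equations with entropy transport. \emph{J. Differential Equations}, 261, 2016.

\bibitem[PS21]{PS} M. Pokorn\'y and E. Sk\v r\'i\v sovsk\'y. Weak solutions for compressible Navier--Stokes--Fourier system in two space dimensions with adiabatic exponent almost one. \emph{Acta Appl. Math.}, 172, 2021.

\bibitem[PW15]{PW} P. I. Plotnikov and W. Weigant. Isothermal Navier--Stokes equations and Radon transform. \emph{SIAM J. Math. Anal.}, 47, 2015.

\bibitem[Ser19]{Serre} D. Serre. Compensated integrability. Applications to the Vlasov--Poisson equation and other models of mathematical physics. \emph{J. Math. Pures Appl.}, 127, 2019.

\bibitem[Xin98]{Xin} Z. Xin. Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density. \emph{Comm. Pure Appl. Math.}, 51, 1998.

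\bibitem[Yu26]{Yu} C. Yu. Endpoint compactness and finite-energy weak solutions for the 2D isothermal compressible Navier--Stokes. arXiv:2610.12387, 2026.

\end{thebibliography}

\end{document}
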